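\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\LH}{{\mathcal L}(H)}
\newcommand{\Rat}{{\mathcal R}}

\title[$K$-spectral sets and quasisimilarity]{Polynomially bounded operators and $K$-spectral sets up to quasisimilarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a polynomially bounded operator on a Hilbert space need not be quasisimilar to a contraction, even if it is cyclic. More generally, let $X$ be a compact plane set on which the rational functions are not dense in $C(X)$, and let $K>1$. We construct an operator which has $X$ as a $K$-spectral set and is not quasisimilar to any operator with a normal $\partial X$-dilation. This determines all compact plane sets for which the $K$-spectral property implies the complete one.
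\end{abstract}

\maketitle

\section{Introduction and the statement of the main results.}

Throughout, $X$ is a nonempty compact subset of $\C$. We write $\Rat(X)$ for the rational functions with poles off $X$, and $R(X)$ for their closure in $C(X)$. For a scalar or matrix-valued function $f$ we put $\|f\|_X=\sup_{x\in X}\|f(x)\|$.

\medskip
\noindent{\bf Spectral and complete spectral sets.}
Let $T\in\LH$ be a Hilbert space operator with $\sigma(T)\subset X$. One calls $X$ a \emph{$K$-spectral set} for $T$ when $\|f(T)\|\le K\|f\|_X$ on $\Rat(X)$, and a \emph{complete} $K$-spectral set when this estimate also holds for matrices over $\Rat(X)$ of every size. For $K=1$ the letter $K$ is dropped. The operator is \emph{polynomially bounded} if the closed unit disk $\overline\D$ is $K$-spectral for some $K$.

A \emph{normal $\partial X$-dilation} of an operator $B$ with $\sigma(B)\subset X$ is a normal operator $N$ on a larger space, with $\sigma(N)\subset\partial X$, such that $f(N)$ compresses to $f(B)$ for all $f\in\Rat(X)$. For $X=\overline\D$, the operators having such a dilation are the contractions. By theorems of Arveson and Paulsen, $X$ is a complete $K$-spectral set for $T$, for some $K$, exactly when $T$ is similar to an operator with a normal $\partial X$-dilation; see \cite[Chapters 7 and 9]{paul}.

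Two operators $T$ and $B$ are \emph{quasisimilar} if there are injective operators $U$ and $V$ with dense ranges such that
\begin{equation}\label{inter}
UT=BU,\qquad TV=VB .
\end{equation}

\medskip
\noindent{\bf The problem.}
Badea, Beckermann and Crouzeix \cite{bbc} showed that a finite intersection of spectral disks of the Riemann sphere is a complete $K$-spectral set, and deduced a dilation up to similarity. For two disks the optimal constant is now known to be $2$ \cite{puts}. Such results start from estimates with constant one. What remains of dilation theory if one only knows a scalar estimate with a constant $K>1$?

For the disk, Pisier \cite{pis} answered Halmos' question \cite{hal} by constructing a polynomially bounded operator which is not similar to a contraction; other proofs are in \cite{dapa,kis}. This left two questions.

The first is whether every polynomially bounded operator is at least \emph{quasisimilar} to a contraction; see \cite{bepr,muto}. A positive answer would be of real use, since quasisimilarity preserves the existence of nontrivial hyperinvariant subspaces. Bercovici and Prunaru \cite{bepr} proved that each of the two relations in \eqref{inter} can be achieved separately, with two different contractions. Power bounded operators of class $C_{11}$ are quasisimilar to unitaries \cite{nafo}. The cyclic counterexamples to Halmos' question constructed by Gamal' \cite{gam} are quasisimilar to contractions. M\"uller and Tomilov \cite{muto} gave a negative answer for the larger class of power bounded operators. To our knowledge the polynomially bounded case has remained open.

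The second question, raised in \cite{pis}, is whether the disk algebra can be replaced in Pisier's theorem by any proper uniform algebra. For $R(X)$, his example can be transplanted when $X$ has a reasonable piece of boundary. However, $R(X)$ can differ from $C(X)$ even when $X$ has no interior, and then there is no disk to work in.

\medskip
\noindent{\bf The main result.}
We answer the first question, and the second one for all the algebras $R(X)$. If $W$ commutes with $T$, let $\gamma(W)\in[0,\infty]$ be the completely bounded norm of the map $f\mapsto Wf(T)$, that is, the best constant in
\begin{equation}\label{gamma}
\big\|\big(Wf_{ab}(T)\big)\big\|\le\gamma(W)\,\|(f_{ab})\|_X
\end{equation}
over all square matrices $(f_{ab})$ with entries in $\Rat(X)$. Note that $\|W\|\le\gamma(W)$, and that $X$ is a complete $K$-spectral set if and only if $\gamma(I)\le K$.

\begin{theorem}\label{thm0}
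Suppose that $R(X)\ne C(X)$, and let $K>1$. There is an operator $T$ on a separable Hilbert space $H\neq\{0\}$ such that $X$ is a $K$-spectral set for $T$, while $\gamma(W)=\infty$ for every nonzero operator $W$ commuting with $T$. In particular, $T$ is not quasisimilar to any operator with a normal $\partial X$-dilation.
\end{theorem}

The last assertion follows from the preceding one. Indeed, suppose that \eqref{inter} holds and that $B$ has a normal $\partial X$-dilation. Then $W=VU$ commutes with $T$ and $Wf(T)=Vf(B)U$. Thus $\gamma(W)\le\|U\|\,\|V\|$, and so $VU=0$. Hence $U$ and $V$ cannot even both be injective.

\medskip
\noindent{\bf The quasisimilarity question for the disk.}
For $X=\overline\D$ the example can be chosen in a very familiar class.

\begin{theorem}\label{thm1}
Let $K>1$. There is a Hilbert space of scalar analytic functions on $\D$, containing the polynomials as a dense subspace, on which the operator $T$ of multiplication by $z$ satisfies
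\[
\|p(T)\|\le K\|p\|_{\overline\D}\quad\text{for every polynomial }p,
\]
and $\gamma(W)=\infty$ for every nonzero $W$ commuting with $T$. Thus $T$ is cyclic and polynomially bounded, and it is not quasisimilar to a contraction.
\end{theorem}

\medskip
\noindent{\bf Normal $\partial X$-dilations.}
Theorem~\ref{thm0} leads to the following characterization.

\begin{corollary}\label{cor1}
For a compact set $X\subset\C$ the following are equivalent.
\begin{enumerate}
\item[(a)] $R(X)=C(X)$.
\item[(b)] If $X$ is $K$-spectral for an operator, then it is a complete $K'$-spectral set for that operator, for some $K'$.
\item[(c)] If $X$ is $K$-spectral for an operator, then that operator is quasisimilar to one with a normal $\partial X$-dilation.
\end{enumerate}
\end{corollary}

If (a) holds, then $X=\partial X$, and every bounded unital representation of $C(X)$ is similar to a $*$-representation \cite[Chapter 9]{paul}. The operator is then similar to a normal one, which gives (b) and (c). If (a) fails, Theorem~\ref{thm0} contradicts both (b) and (c).

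In particular, let $X$ be an intersection of disks as in \cite{bbc}, compact and with nonempty interior. Each of the disks is $K$-spectral for the operator of Theorem~\ref{thm0}. So the dilation obtained in \cite{bbc} is lost, even up to quasisimilarity, as soon as the constant $1$ in the hypothesis is replaced by $1+\varepsilon$.

\medskip
\noindent{\bf Outline of the proof and organization of the paper.}
A direct sum of matrices with growing complete constants is of no use here, because $W$ can multiply the summands by small scalars. We therefore tie the summands together in one space of functions, in such a way that every $W$ in the commutant is multiplication by a scalar function $w$ with a mean value property. If $w$ is nonzero at one point, it cannot be small on all the summands.

Section~\ref{s2} contains a version of Pisier's estimate which uses only representing measures, and hence makes sense on sets without interior. Section~\ref{s3}, which can be read independently, proves Theorem~\ref{thm1}. In Section~\ref{s4} we prove Theorem~\ref{thm0} when $X$ contains what we call an admissible set. In Section~\ref{s5} we show that such a set exists whenever $R(X)\ne C(X)$.

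\section{Two basic lemmas}\label{s2}

We consider a finite filtration $\mathcal F_0\subset\dots\subset\mathcal F_n$, with conditional expectations $\E_j$. For a martingale $y=(y_j)$ with values in a finite-dimensional Hilbert space, we put $\Delta_jy=y_j-y_{j-1}$ and $\|y\|_2^2=\E|y_n|^2$. The first lemma is the standard Carleson embedding for martingales.

\begin{lemma}\label{carl}
Let $b$ and $y$ be bounded martingales, and assume that $\E_{j-1}|b_n-b_{j-1}|^2\le1$ for $1\le j\le n$. Then
\[
\sum_{j=1}^n\E\big(|\Delta_jb|^2|y_{j-1}|^2\big)\le4\|y\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $M_0=0$ and $M_j=\max_{i<j}|y_i|^2$. The sum is at most
\[
\E\sum_{i=1}^n(M_i-M_{i-1})\sum_{j\ge i}|\Delta_jb|^2 .
\]
The factor $M_i-M_{i-1}$ is nonnegative and $\mathcal F_{i-1}$-measurable, and $\E_{i-1}\sum_{j\ge i}|\Delta_jb|^2=\E_{i-1}|b_n-b_{i-1}|^2\le1$. We obtain the bound $\E M_n$, and Doob's inequality concludes the proof.
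\end{proof}

Let $S$ be a countable subset of $X$. A measure $\nu\in\ell^1(S)$ \emph{represents} a point $x$ if $\int g\,d\nu=g(x)$ for all $g\in R(X)$. An \emph{analytic chain} is a Markov chain $x_0,\dots,x_n$ in $S$, with any initial law, in which each transition probability represents the point it starts from. We use the filtration generated by the chain. For a function $v$ on $S$ we write $v_j=v(x_j)$. Thus $(g_j)$ is a martingale for every $g\in R(X)$.

Let $N=2^n$, and let $C_1,\dots,C_n$ be the usual real $N\times N$ matrices satisfying the canonical anticommutation relations (see \cite[Chapter 10]{paul}). We use only the following two properties. With $C(\beta)=\sum_j\beta_jC_j$,
\begin{equation}\label{car}
\|C(\beta)\|=|\beta|\quad(\beta\in\C^n),\qquad
\sum_{a,b}(C_l)_{ab}(C_j)_{ab}=\frac N2\,\delta_{lj}.
\end{equation}

Let $\mathcal Y$ be the linear span of the martingales $y_j=\sigma(x_0)v(x_j)$, where $\sigma$ is a bounded function on $S$ and $v\in R(X)^N$. For $g\in R(X)$ and $y\in\mathcal Y$, the process $gy=(g_jy_j)$ is again in $\mathcal Y$. Fix $\mathcal F_j$-measurable variables $\zeta_j$ with $|\zeta_j|\le1$. For a square integrable $\C^N$-valued martingale $v$ and for $y\in\mathcal Y$, define
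\[
\Gamma(v,y)=\sum_{j=1}^n\E\big(\bar\zeta_j\;y_{j-1}^{\mathsf T}\,C_j\,\Delta_jv\big),\qquad
\|v\|_\Gamma=\sup_{y\in\mathcal Y,\ \|y\|_2\le1}|\Gamma(v,y)| .
\]
Here $\mathsf T$ denotes the transpose. Being the norm of a linear functional on a pre-Hilbert space, $\|\cdot\|_\Gamma$ is a Hilbertian seminorm. It vanishes on constant vectors, and the Cauchy--Schwarz inequality gives $\|v\|_\Gamma\le\sqrt n\,\|v\|_2$. If $g\in R(X)$, and both $v$ and $gv$ are square integrable martingales, then $\Delta_j(gv)-g_{j-1}\Delta_jv=(\Delta_jg)v_j$. Hence
\begin{equation}\label{comm}
\Gamma(gv,y)-\Gamma(v,gy)=\sum_{j=1}^n\E\big(\bar\zeta_j\,\Delta_jg\;y_{j-1}^{\mathsf T}C_jv_j\big).
\end{equation}

The next lemma follows the martingale argument given by Pisier \cite{pis} for the disk. The point to notice is that nothing more than an analytic chain is needed.

\begin{lemma}\label{key}
For $g\in R(X)$, $v\in R(X)^N$ and $y\in\mathcal Y$,
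\[
|\Gamma(gv,y)-\Gamma(v,gy)|\le9\,\|g\|_X\|v\|_2\|y\|_2 .
\]
\end{lemma}

\begin{proof}
Assume that $\|g\|_X$, $\|v\|_2$ and $\|y\|_2$ are at most $1$, and write $v_j=v_{j-1}+\Delta_jv$ in \eqref{comm}. By the Cauchy--Schwarz inequality and Lemma~\ref{carl}, the contribution of $\Delta_jv$ is at most
\[
\sum_j\E\big(|\Delta_jg|\,|y_{j-1}|\,|\Delta_jv|\big)\le2 .
\]

To treat the other part, put $\beta_j=\E_{j-1}(\bar\zeta_j\Delta_jg)$ and $\beta=(\beta_1,\dots,\beta_n)$. Since $R(X)$ is an algebra, $(v_jy_j^{\mathsf T})_j$ is a martingale. The remaining part is therefore
\[
J=\sum_j\E\big(\beta_j\,y_{j-1}^{\mathsf T}C_jv_{j-1}\big)=\E\big(y_n^{\mathsf T}C(\beta)v_n\big).
\]
For $0\le i\le n$ we have
\[
\E_i\sum_{j>i}|\beta_j|^2\le\E_i\sum_{j>i}|\Delta_jg|^2\le1 .
\]
Consider the martingale $b_i=\E_i\beta$. As $\beta_j$ is $\mathcal F_{j-1}$-measurable, the last inequality gives
\[
|b_0|\le1,\qquad|\Delta_ib|\le2,\qquad\E_{i-1}|b_n-b_{i-1}|^2\le1 .
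\]
By orthogonality of martingale differences,
\[
J=\E\big(y_0^{\mathsf T}C(b_0)v_0\big)+\sum_{i=1}^n\E\Big(y_i^{\mathsf T}C(\Delta_ib)v_i-y_{i-1}^{\mathsf T}C(\Delta_ib)v_{i-1}\Big).
\]
Using \eqref{car} and then Lemma~\ref{carl}, we get
\[
|J|\le1+\sum_i\E\Big(|\Delta_ib|\big(|y_{i-1}||\Delta_iv|+|v_{i-1}||\Delta_iy|+|\Delta_iy||\Delta_iv|\big)\Big)\le7 .\qedhere
\]
\end{proof}

\begin{corollary}\label{renorm}
For $\varepsilon>0$, the Hilbertian seminorm $q(v)=\big(\|v\|_2^2+\varepsilon^2\|v\|_\Gamma^2\big)^{1/2}$ satisfies
\[
q(gv)\le(1+9\varepsilon)\|g\|_X\,q(v),\qquad g\in R(X),\ v\in R(X)^N .
\]
\end{corollary}

\begin{proof}
We have $\|gv\|_2\le\|g\|_X\|v\|_2$, and $\|gv\|_\Gamma\le\|g\|_X(\|v\|_\Gamma+9\|v\|_2)$ by Lemma~\ref{key}. Apply the triangle inequality in $\mathbb R^2$.
\end{proof}

\section{The disk case: proof of Theorem~\ref{thm1}}\label{s3}

Here $X=\overline\D$. Fix $1<K'<K$. By Pisier's theorem \cite{pis}, there is an operator $P$ for which $X$ is $K'$-spectral, but not a complete $m$-spectral set for any $m$. (His operator is a $2\times2$ triangular matrix with contractions on the diagonal, and a diagonal similarity brings its constant close to $1$. The existence of $P$ also follows from Theorem~\ref{thm0}, whose proof does not use this section.)

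\medskip
\noindent{\it Reduction to matrices.}
For each $m\ge1$ there is a matrix $A_m$, whose eigenvalues are simple, lie in $\D$ and have distinct moduli, such that $X$ is $K$-spectral but not a complete $m$-spectral set for $A_m$.

To see this, choose a matrix polynomial $\Phi$ with $\|\Phi\|_X\le1$ and a unit vector $\xi$ with $\|\Phi(P)\xi\|>m$. Let $J$ be the nilpotent Jordan block of size $L$. Since $J$ has a unitary dilation,
\[
\|p(P\otimes J)\|\le\sup_{|\omega|=1}\|p(\omega P)\|\le K'\|p\|_X
\]
for every polynomial $p$. With $\eta=L^{-1/2}(1,\dots,1)$, we have $\|J^i\eta-\eta\|\to0$ as $L\to\infty$ for each fixed $i$. Hence $\|\Phi(P\otimes J)(\xi\otimes\eta)\|>m$ for large $L$. The components of $\xi\otimes\eta$ generate a finite-dimensional invariant subspace, because $P\otimes J$ is nilpotent. Restrict to this subspace. By Cauchy's formula on $|z|=1/2$, the functional calculus depends continuously, in norm, on a matrix close to this restriction. A small perturbation now gives $A_m$.

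\medskip
\noindent{\it Moving the matrices towards the circle.}
Put $\varphi_r(z)=(z+r)/(1+rz)$ for $0\le r<1$. If $|\lambda|\ne|\lambda'|$, then $|\varphi_r(\lambda)|=|\varphi_r(\lambda')|$ is a polynomial equation in $r$ which fails at $r=0$, so it has finitely many solutions. Let $(m_k)_{k\ge1}$ take every positive integer value infinitely often. We can choose inductively $r_k\to1$ and $0<s_k\uparrow1$ such that the eigenvalues of $\varphi_{r_k}(A_{m_k})$ have distinct moduli, all in the interval $(s_k,s_{k+1})$. Take an integer $q_k\ge1/(1-r_k)$ and set
\[
B_k=\bigoplus_{\omega^{q_k}=1}\omega\,\varphi_{r_k}(A_{m_k}).
\]
The disk is $K$-spectral for $B_k$. The eigenvalues of $B_k$ are simple, so $B_k$ has a cyclic unit vector $\xi_k$.

\medskip
\noindent{\it The space.}
For a polynomial $v$, let
\[
p_k(v)^2=\|v(B_k)\xi_k\|^2+\frac1{2\pi}\int_0^{2\pi}|v(s_ke^{i\theta})|^2d\theta,\qquad
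\|v\|^2=\sum_{k\ge1}t_k^2\,p_k(v)^2 .
\]
The weights $t_k>0$, with $t_1=1$ and $t_{k+1}\le t_k/2$, are chosen as follows. Suppose that $t_1,\dots,t_k$ are known. Let $\ell_\lambda$ be the Lagrange polynomials of $\sigma(B_k)$. Every vector $h$ in the space of $B_k$ can be written uniquely as $h=\sum_\lambda c_\lambda\ell_\lambda(B_k)\xi_k$. Put
\[
(L_kh)(z)=\sum_\lambda c_\lambda\,(z/\lambda)^M\ell_\lambda(z).
\]
Then $(L_kh)(B_k)\xi_k=h$, and $L_kh\to0$ uniformly on $|z|\le s_k$ as $M\to\infty$. Fix $M$ so large that $\sum_{i\le k}t_i^2p_i(L_kh)^2\le2t_k^2\|h\|^2$ for all $h$. Since $p_i(v)\le(K+1)\|v\|_X$, we can then take $t_{k+1}$ so small that, whatever the later choices,
\begin{equation}\label{lift}
\|L_kh\|\le\sqrt3\,t_k\|h\|\quad\text{for all }h .
\end{equation}

Let $H$ be the completion of the polynomials. Because of the integrals, a Cauchy sequence converges locally uniformly on $\D$. Each $p_k$ is continuous for this convergence, so $H$ is a space of analytic functions. For polynomials $g$ and $v$ we have $p_k(gv)\le K\|g\|_Xp_k(v)$. Thus $X$ is $K$-spectral for the operator $T$ of multiplication by $z$.

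\medskip
\noindent{\it Conclusion.}
Let $W\neq0$ commute with $T$, and suppose that $\gamma=\gamma(W)<\infty$. Then $W$ is multiplication by $w=W1$. Point evaluations are eigenvectors of $W^*$, so $w$ is bounded. We apply \eqref{gamma} to vectors with components of the form $L_kh$, and use \eqref{lift} and $\|v\|\ge t_k\|v(B_k)\xi_k\|$. This gives
\begin{equation}\label{twist}
\big\|\big(w(B_k)f_{ab}(B_k)\big)\big\|\le\sqrt3\,\gamma\,\|(f_{ab})\|_X
\end{equation}
for all matrices over $\Rat(X)$ and all $k$.

Since $w\neq0$, it has a nonzero nontangential limit $w(\zeta)$ at some point $\zeta$ of the circle. Fix $m$, and let $k\to\infty$ through the indices with $m_k=m$. Choose $\omega_k$ with $\omega_k^{q_k}=1$ and $|\omega_k-\zeta|\le\pi(1-r_k)$. For fixed $\lambda\in\D$, both $|1-\varphi_r(\lambda)|$ and $1-|\varphi_r(\lambda)|$ are comparable to $1-r$. Hence $\omega_k\varphi_{r_k}(\lambda)\to\zeta$ nontangentially. As $A_m$ is diagonalizable,
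\[
w\big(\omega_k\varphi_{r_k}(A_m)\big)\to w(\zeta)I .
\]
For large $k$, \eqref{twist} then shows that $X$ is a complete $c$-spectral set for the summand $\omega_k\varphi_{r_k}(A_m)$ of $B_k$, with $c=2\sqrt3\,\gamma/|w(\zeta)|$. By M\"obius invariance the same holds for $A_m$. This is impossible for $m\ge c$. \qed

\section{The case where $X$ contains an admissible set}\label{s4}

For a general $X$ we have neither M\"obius maps nor boundary values. The following notion replaces them. A nonempty countable set $S\subset X$ is \emph{admissible} if, for every nonempty finite $S_0\subset S$ and every $\eta>0$, there are a function $u\in R(X)$ and probability measures $\rho_x$ on $S$, $x\in S_0$, such that
\begin{equation}\label{adm}
\|u\|_X\le1,\qquad u|_{S_0}=0,\qquad\rho_x\text{ represents }x,\qquad\int(1-|u|^2)\,d\rho_x\le\eta .
\end{equation}
In this section we prove Theorem~\ref{thm0} assuming that such a set $S$ is given. We may suppose that $K\le2$, and we put $\varepsilon=(K-1)/9$.

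\begin{lemma}\label{chain}
For every probability $\rho$ on $S$ and every $n\ge1$, there are an analytic chain $x_0,\dots,x_n$ with initial law $\rho$ and functions $f_1,\dots,f_n$ in the unit ball of $R(X)$ such that, with $\zeta_j=f_j(x_j)$,
\[
\E\,\big|1-\bar\zeta_j\,\Delta_jf_j\big|^2\le1/n,\qquad1\le j\le n .
\]
\end{lemma}

\begin{proof}
Let $\eta=1/(2n)$. Suppose that $x_{j-1}$ has been constructed, and choose a finite set $S_0$ which contains it with probability at least $1-\eta$. Take $f_j=u$ from \eqref{adm}. From a point $x\in S_0$ the chain moves with law $\rho_x$, and at the other points it does not move. The variable $1-\bar\zeta_j\Delta_jf_j$ equals $1-|f_j(x_j)|^2$ if $x_{j-1}\in S_0$, and $1$ otherwise. It takes its values in $[0,1]$ and has mean at most $2\eta$.
\end{proof}

\medskip
\noindent{\it Construction of the operator.}
Let $(e_a)$ be the canonical basis of $\ell^2$, and let $\mathcal D$ be the space of finite sums $\sum_ag_ae_a$ with $g_a\in R(X)$, regarded as functions from $S$ to $\ell^2$. The letter $e$ will denote a finitely supported vector, or the corresponding constant function. Put $t_k=1/k!$. We shall define Hilbertian seminorms $p_k$ on $\mathcal D$, $k\ge0$, such that
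\begin{gather}
p_k(gv)\le K\|g\|_X\,p_k(v),\qquad p_k(e)\le|e|,\label{p1}\\
\|P_kv\|_{L^2(\mu_k)}\le p_k(v)\le M_k\|P_kv\|_{L^2(\mu_k)} .\label{p2}
\end{gather}
Here $\mu_k$ is a probability on $S$, $P_k$ is an orthogonal projection of $\ell^2$, and $M_k$ is a constant. We start with $p_0(v)=\|v\|_{L^2(\mu_0)}$, where $\mu_0$ charges every point of $S$.

Let $\mathcal P$ be the countable set consisting of the pairs
\[
(e_a,e_b)\quad\text{and}\quad\Big(\frac{e_a+e_b}{\sqrt2},\frac{e_a-e_b}{\sqrt2}\Big),\qquad a\ne b .
\]
Assign to each $k\ge1$ a point $x^{(k)}\in S$ and a label in $\mathcal P\cup\{\star\}$, so that every combination of a point and a label occurs infinitely often.

Suppose that $p_0,\dots,p_{k-1}$ are defined. Choose a finite set $S_0\ni x^{(k)}$ with
\begin{equation}\label{past}
\sum_{i<k}t_i^2M_i^2\,\mu_i(S\setminus S_0)\le t_{k+1}^2 .
\end{equation}
Apply \eqref{adm} with $\eta=t_{k+1}^2$. Call $u_k$ the resulting function and $\rho_k$ the measure representing $x^{(k)}$. There are two cases.

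\medskip
\noindent{\bf Case 1.} The label is a pair $(e,e')$. We set $p_k(v)=\|\langle v,e'\rangle\|_{L^2(\rho_k)}$ and $\mu_k=\rho_k$.

\medskip
\noindent{\bf Case 2.} The label is $\star$. We take the chain and the variables $\zeta_j$ of Lemma~\ref{chain}, with $\rho=\rho_k$ and $n=k$. Let $P_k$ be the projection onto the first $N=2^k$ coordinates, and let $\mu_k$ be the law of $x_n$. We set $p_k(v)=q(P_kv)$, with $q$ as in Corollary~\ref{renorm}.

\medskip
Properties \eqref{p1} and \eqref{p2} hold in both cases. Let $H$ be the completion of $\mathcal D$ for the norm
\[
\|v\|^2=\sum_{k\ge0}t_k^2\,p_k(v)^2 .
\]
This space is separable and nonzero. Because of $p_0$, a Cauchy sequence $v^{(m)}$ converges pointwise on $S$ to a function $v$. By \eqref{p2}, $P_kv^{(m)}\to P_kv$ in $L^2(\mu_k)$ for each $k$. In particular, $v=0$ implies $p_k(v^{(m)})\to0$ for all $k$, and hence $\|v^{(m)}\|\to0$. So $H$ is a space of functions from $S$ to $\ell^2$. In Case 2, the process $(P_kv(x_j))_j$ is a square integrable martingale for every $v\in H$. In both cases $p_k$ is given on $H$ by the same formula as on $\mathcal D$.

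By \eqref{p1}, multiplication by $g\in R(X)$ has norm at most $K\|g\|_X$ on $H$. Let $T$ be multiplication by $z$. Then $\sigma(T)\subset X$, and $X$ is $K$-spectral for $T$. Every operator commuting with $T$ commutes with all these multiplications, and \eqref{gamma} extends to matrices over $R(X)$.

We record two estimates. First, \eqref{p1}, \eqref{p2} and \eqref{past} give
\[
\sum_{i\ne k}t_i^2p_i(u_ke)^2\le\Big(t_{k+1}^2+K^2\sum_{i>k}t_i^2\Big)|e|^2\le9\,t_{k+1}^2|e|^2 .
\]
Therefore, for a unit vector $e$ and $k\ge1$,
\begin{equation}\label{test}
\|e\|\le2,\qquad\|u_ke\|\le t_k\,p_k(u_ke)+3t_{k+1}\le4t_k .
\end{equation}
Second, let $\psi$ be a limit of functions of $R(X)$, both pointwise on $S$ and in $L^2(\rho_k)$. Then $\psi(x^{(k)})=\int\psi\,d\rho_k$. Since $(1-|u_k|)^2\le1-|u_k|^2$, it follows that
\begin{equation}\label{mean}
|\psi(x^{(k)})|\le\int|u_k\psi|\,d\rho_k+t_{k+1}\|\psi\|_{L^2(\rho_k)} .
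\end{equation}

\begin{lemma}\label{scalar}
Every $W\in\LH$ commuting with $T$ is multiplication by a scalar function $w$ on $S$.
\end{lemma}

\begin{proof}
Fix $x\in S$ and $(e,e')\in\mathcal P$, and put $\psi=\langle We,e'\rangle$. Let $k$ be an index with point $x$ and label $(e,e')$. As $e\perp e'$, we have $p_k(u_ke)=0$. Hence, by \eqref{test},
\[
\|u_k\psi\|_{L^2(\rho_k)}=p_k\big(W(u_ke)\big)\le\frac{3t_{k+1}}{t_k}\|W\|,\qquad
\|\psi\|_{L^2(\rho_k)}=p_k(We)\le\frac2{t_k}\|W\| .
\]
Now \eqref{mean} gives $|\psi(x)|\le5\|W\|/(k+1)$. There are infinitely many such $k$, so $\psi(x)=0$.

The pairs $(e_a,e_b)$ show that $We_a=w_ae_a$ for scalar functions $w_a$. The other pairs show that $w_a=w$ does not depend on $a$. Thus $Wv=wv$ on $\mathcal D$, and hence on $H$.
\end{proof}

\begin{lemma}\label{zero}
If $W$ commutes with $T$ and $\gamma=\gamma(W)<\infty$, then $W=0$.
\end{lemma}

\begin{proof}
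Let $w$ be as in Lemma~\ref{scalar}, and fix $x\in S$. Let $k$ be an index with point $x$ and label $\star$. We use the chain of that step, with $n=k$ and $N=2^k$. The indices $a,b$ run from $1$ to $N$.

Put $\psi=wu_k$, so that $\psi e_b=W(u_ke_b)$. By \eqref{test} we have $p_k(\psi e_b)\le4\gamma$. Thus $(\psi_j)$ is a martingale, and
\begin{equation}\label{psi}
\|\psi\|_2\le4\gamma,\qquad\|\psi e_b\|_\Gamma\le4\gamma/\varepsilon .
\end{equation}
Consider the matrix function $\Phi=\sum_{l=1}^nf_lC_l$. By \eqref{car}, $\|\Phi\|_X\le\sqrt n$. We apply \eqref{gamma} to $\Phi$ and to the vector $(u_ke_b)_b\in H^N$. The functions $V_a=\sum_b\Phi_{ab}\,\psi e_b$ then satisfy $\sum_a\|V_a\|^2\le16\gamma^2nNt_k^2$. Since $\|V_a\|\ge t_k\varepsilon\|V_a\|_\Gamma$, we obtain
\begin{equation}\label{upper}
\sum_a\|V_a\|_\Gamma\le4\gamma N\sqrt n/\varepsilon .
\end{equation}

Choose $\sigma=\sigma(x_0)$ of modulus one with $\sigma\psi_0=|\psi_0|$. Apply \eqref{comm} with $g=\Phi_{ab}$, $v=\psi e_b$ and $y=\sigma e_a$, and sum over $a$ and $b$. The second relation in \eqref{car} gives
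\begin{equation}\label{identity}
\sum_a\Gamma(V_a,\sigma e_a)-\sum_b\Gamma\Big(\psi e_b,\ \sigma\sum_a\Phi_{ab}e_a\Big)
=\frac N2\sum_{j=1}^n\E\big(\bar\zeta_j\,\Delta_jf_j\;\sigma\psi_j\big).
\end{equation}
The columns of $\Phi$ have norm at most $\sqrt n$. So, by \eqref{psi} and \eqref{upper}, the left-hand side has modulus at most $8\gamma N\sqrt n/\varepsilon$. On the right-hand side, $\E(\sigma\psi_j)=\E|\psi_0|$ by the martingale property. By Lemma~\ref{chain} and \eqref{psi}, each of the $n$ expectations differs from $\E|\psi_0|$ by at most $4\gamma/\sqrt n$. Hence \eqref{identity} yields
\[
\int|u_kw|\,d\rho_k=\E|\psi_0|\le\frac{16\gamma}{\varepsilon\sqrt n}+\frac{4\gamma}{\sqrt n}\le\frac{20\gamma}{\varepsilon\sqrt k}.
\]

Finally, $(w(x_j))_j$ is also a martingale, so $\|w\|_{L^2(\rho_k)}\le p_k(We_1)\le2\gamma/t_k$. Applying \eqref{mean} to $w$, we get
\[
|w(x)|\le\frac{20\gamma}{\varepsilon\sqrt k}+\frac{2\gamma}{k+1}.
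\]
This holds for infinitely many $k$. Therefore $w(x)=0$.
\end{proof}

\section{Completing the proof of Theorem~\ref{thm0}}\label{s5}

It remains to find an admissible set. Let $\delta_x$ denote evaluation at $x$, and put $d(x,y)=\|\delta_x-\delta_y\|_{R(X)^*}$. A point $x\in X$ is a \emph{peak point} if some $g\in R(X)$ satisfies $g(x)=1$ and $|g|<1$ elsewhere on $X$. Let $Q$ be the set of points of $X$ which are not peak points. We use three classical theorems; see also \cite{con}.

\begin{itemize}
\item (Bishop \cite{bis}.) If $R(X)\ne C(X)$, then $Q$ has positive area.
\item (Browder \cite{bro}.) If $x\in Q$ and $r>0$, then the ball $\{y\in X:d(x,y)<r\}$ has area density one at $x$.
\item (Davie \cite{dav}.) If a bounded sequence in $R(X)$ converges to $f$ almost everywhere on $Q$ for area measure, and $|f|\le s$ on $Q$, then there is a sequence $f_n\in R(X)$ with $\|f_n\|_X\le s$ which converges to $f$ almost everywhere on $Q$.
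\end{itemize}

A peak point is at distance at least $1$ from every other point. So the balls in Browder's theorem lie in $Q$ when $r<1$. Since they have positive area, the metric space $(Q,d)$ is separable and has no isolated points.

From now on we assume that $R(X)\ne C(X)$, and we let $S$ be a countable $d$-dense subset of $Q$. Let $\mathcal M$ be the closed linear span of $\{\delta_x:x\in S\}$ in $R(X)^*$. Representations of the following kind go back to Brown, Shields and Zeller \cite{bsz} for the disk.

\begin{lemma}\label{atoms}
For $\ell\in\mathcal M$ and $\delta>0$, there is $\nu\in\ell^1(S)$ with $\|\nu\|_1\le\|\ell\|+\delta$ and $\ell(g)=\int g\,d\nu$ for all $g\in R(X)$.
\end{lemma}

\begin{proof}
It suffices to show that the adjoint of the natural map $\ell^1(S)\to\mathcal M$ is isometric. Let $\Lambda\in\mathcal M^*$ and $s=\sup_{x\in S}|\Lambda(\delta_x)|$. By the Hahn--Banach and Goldstine theorems, there is a bounded sequence in $R(X)$ which converges to $\Lambda(\delta_x)$ at every $x\in S$. Bounded subsets of $R(X)$ are equicontinuous for $d$. So this sequence converges everywhere on $Q$ to a $d$-continuous function $f$, with $|f|\le s$.

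Take the sequence $(f_n)$ given by Davie's theorem. By Browder's theorem it converges to $f$ on a $d$-dense subset of $Q$, hence everywhere on $Q$. Thus $|\Lambda(\ell)|=\lim|\ell(f_n)|\le s\|\ell\|$ for every finite combination $\ell$ of the $\delta_x$, $x\in S$. This gives $\|\Lambda\|\le s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm0}]
By Section~\ref{s4}, we only have to check that $S$ is admissible. Let $S_0=\{y_1,\dots,y_r\}\subset S$ and $0<\theta\le1$. We shall obtain \eqref{adm} with $\eta=12\theta$.

\medskip
\noindent{\it An extremal problem.}
Let $\ell_1,\dots,\ell_r$ be the Lagrange polynomials of $S_0$, and $M=\max_i\|\ell_i\|_X$. Choose distinct points $y_1',\dots,y_r'\in S\setminus S_0$ with $\sum_id(y_i,y_i')<1/(2M)$. Put $L=\sum_i\delta_{y_i'}$, and choose $c_1,\dots,c_r\in\C$ so that
\[
\ell=L-\sum_ic_i\delta_{y_i}
\]
has minimal norm. Taking all $c_i=1$ shows that $\|\ell\|<1/(2M)$. Hence $|L(\ell_i)-c_i|=|\ell(\ell_i)|<1/2$. We also have $|L(\ell_i)-1|<1/2$. It follows that $c_i\ne0$ for every $i$.

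Let $0<\delta<1$. By minimality and the Hahn--Banach theorem, $\|\ell\|$ is the norm of the restriction of $\ell$ to the functions vanishing on $S_0$. So there is $u\in R(X)$ with
\[
\|u\|_X\le1,\qquad u|_{S_0}=0,\qquad|\ell(u)|\ge\|\ell\|-\delta .
\]
With $\nu$ as in Lemma~\ref{atoms}, we get $\int(1-|u|)\,d|\nu|\le2\delta$. Put $\phi=1-|u|^2$; then $\int\phi\,d|\nu|\le4\delta$.

Let $q_i$ be a polynomial, independent of $\delta$, which equals $-1/c_i$ at $y_i$ and vanishes at the other $2r-1$ points $y_j$, $y_j'$. The measure $\nu_i=q_i\nu$ represents $y_i$, and
\begin{equation}\label{nui}
\|\nu_i\|_1\le c,\qquad\int\phi\,d|\nu_i|\le c\,\delta,
\end{equation}
where $c$ does not depend on $\delta$. We now choose an integer $m\ge1$ with $(2c)^{1/m}<1+\theta$, and we fix $\delta=e^{-m}$. This determines $u$.

\medskip
\noindent{\it Reducing the norm of the measures.}
Let $\mathcal B$ be the weak* closure of $R(X)|_S$ in $\ell^\infty(S)$. It is an algebra, and $g(y_i)=\int g\,d\nu_i$ for all $g\in\mathcal B$. Suppose that $g\in\mathcal B$ and $|g|\le e^{\phi}$ on $S$. Since $0\le\phi\le1$, we have $e^{m\phi}\le1+e^m\phi$. Thus, by \eqref{nui},
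\[
|g(y_i)|^m\le\int e^{m\phi}\,d|\nu_i|\le2c .
\]
By duality, the supremum of $|g(y_i)|$ over these functions $g$ is the distance, for the norm $\int e^\phi\,d|\cdot|$, from the point mass at $y_i$ to the annihilator of $R(X)$ in $\ell^1(S)$. Hence $y_i$ is represented by some $\nu'\in\ell^1(S)$ with $\int e^\phi\,d|\nu'|<1+\theta$. The positive measure $\tau=|\nu'|$ has mass at least $1$, so
\[
\tau(S)<1+\theta,\qquad\int\phi\,d\tau<\theta .
\]

\medskip
\noindent{\it Making the measures positive.}
We use a classical projection argument (see \cite[Chapter II]{gamelin}). In the closure of $R(X)$ in $L^2(\tau)$, let $h$ be the element of least norm with $\int h\,d\nu'=1$. It is orthogonal to the kernel of the functional $v\mapsto\int v\,d\nu'$. This kernel contains $1-h$, and it contains $(g-g(y_i))h$ for every $g\in R(X)$. Therefore the probability measure
\[
\rho_{y_i}=|h|^2\tau/\|h\|^2
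\]
represents $y_i$, and $\|1-h\|^2=\tau(S)-\|h\|^2$. The Cauchy--Schwarz inequality gives $\|h\|^2\ge1/(1+\theta)$, whence $\|1-h\|^2\le2\theta$. Finally,
\[
\int\phi\,d\rho_{y_i}\le(1+\theta)\int\phi\,\big(2+2|1-h|^2\big)\,d\tau\le12\theta .
\]
This proves \eqref{adm}, and with it the theorem.
\end{proof}

\begin{rem}
The plane is used in an essential way only in this last section. The construction of Section~\ref{s4} applies to any uniform algebra with an admissible set of characters, and gives a bounded representation which is not completely bounded. It does not apply when every character is a peak point. Pisier's question for arbitrary proper uniform algebras is therefore not settled here.
\end{rem}

\end{document}
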